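# Braid Index and Arc Index of Satellite Knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the braid index $\beta$ and the arc index $\alpha$ of a satellite knot $K$ are at least those of its companion $J$. If the pattern has winding number $n$, then $\beta(K)-1\ge n(\beta(J)-1)$ and $\alpha(K)-2\ge n(\alpha(J)-2)$, and both bounds are sharp for every $n\ge1$. If it has wrapping number $w$, then $\alpha(K)-2\ge \frac w2(\alpha(J)-2)$, and a similar bound holds for $\beta$. Here $\frac w2$ can be replaced by $w$ whenever $J$ is not slice, but not in general.

&nbsp;

In "The braid index of generalized cables" [Wi], R. F. Williams stated a counterpart for closed braids of Schubert's inequality $b(K)\ge w\cdot b(J)$ for bridge numbers [S]: an $n$-strand cable of a nontrivial knot $J$ has braid index $n\beta(J)$. Under connected sum, $\beta-1$ and $\alpha-2$ are additive [BM1, Cr]. The problem for general satellites has remained open. Birman and Menasco studied it through the braid foliation of the companion torus [BM2], and Ito suggested that $\beta(K)\ge n\beta(J)$ for every pattern of winding number $n$ [It]. The best general bound we know of for the arc index is Ketchell's recent inequality $\alpha(K)\ge\frac45(w\,\alpha(J))^{1/7}$ [Ke], which does not decide whether $\alpha(K)\ge\alpha(J)$.

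Theorem 1 below gives linear bounds for both invariants and all satellites. Theorem 2 shows that the winding number bounds are sharp, and that the direct analogue of Schubert's inequality fails by a definite factor. In particular there are cables of braid index $n\beta(J)-(n-1)$. This refutes Ito's suggested inequality and contradicts the theorem of [Wi] as stated. That contradiction can already be read off from Yasui's Legendrian cables [Y] and the Jones conjecture [DP, LM], though we have not seen it noted. We use nothing from [Wi] or [BM2].

Our source of lower bounds in terms of $w$ is the idea behind Schultens' proof of Schubert's theorem [Sch]: make the companion torus taut, then count strands at its level meridian disks. We apply this count after changing the companion. By work of Dynnikov and Prasolov, $\alpha(K)$ and $\beta(K)$ are determined by Legendrian representatives of $K$ and of its mirror image. We transplant the two Legendrian patterns onto a long torus knot, where nearly all of the arc index is accounted for by maxima and minima. The transplant has a cost, which is small unless $J$ is slice. The link between virtually overtwisted solid tori and slice knots that lies behind this is due to Etnyre, Li and Tosun [ELT], following [Y, Mc, CEM]. For slice companions we bound the cost using Khovanov homology.

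&nbsp;

Throughout, $S^3$ carries its unique tight contact structure, $U$ is the unknot, a star denotes the mirror image, and slice means smoothly slice. We use convex surface theory and the classification of tight solid tori as presented in [H]. Slopes are measured so that the meridian has slope $\infty$ and the Seifert longitude has slope $0$.

**Definition 1.** A *pattern* is an oriented knot or link $P\subset S^1\times D^2$ that lies in no ball. Its *winding number* $n\ge0$ and *wrapping number* $w$ are its algebraic and its least geometric intersection number with a meridian disk. Thus $n\le w$ and $n\equiv w \pmod 2$. We write $P_j$ for $P$ with $j$ right-handed full twists added along a meridian disk. We write $P(J)$ for the image of $P$ in a Seifert framed neighborhood of a knot $J$. If $P$ is a knot and $J$ is nontrivial, then $P(J)$ is a *satellite knot* with *companion* $J$.

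**Definition 2.** For an oriented Legendrian link $\Lambda$, set $sl(\Lambda)=tb(\Lambda)+|rot(\Lambda)|$. Let $TB(K)$ and $SL(K)$ be the maxima of $tb$ and $sl$ over Legendrian representatives of $K$.

For a Legendrian link $Q$ in the jet space $J^1(S^1)$, compute $tb$, $rot$ and $sl$ from the front by the usual formulas. The *Legendrian satellite* $S(L,Q)$ is the image of $Q$ in a standard neighborhood of a Legendrian knot $L$. If $L$ has type $J$ and $Q$ has winding number $n$, then $S(L,Q)$ has type $Q_{tb(L)}(J)$, and (see [NT])
$$tb(S(L,Q))=tb(Q)+n^2\,tb(L),\qquad rot(S(L,Q))=rot(Q)+n\,rot(L).$$

**Remark 1.** We rely on the identities
$$TB(K)+TB(K^*)=-\alpha(K),\qquad SL(K)+SL(K^*)=-2\beta(K).\tag{1}$$
The first is proved in [DP]. The second holds for all oriented links and is a restatement of the generalized Jones conjecture, proved in [DP, LM]. They imply $\alpha\ge2\beta$, and clearly $\beta\ge b$.

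We also use Plamenevskaya's inequality $SL(K)\le2\tau(K)-1$ for knots [Pl]. In particular $TB(K)\le SL(K)\le-1$ if $K$ is slice.

**Lemma 1** (The Taut Torus Lemma). *Let $C$ be a nontrivial knot and $Q$ a pattern of wrapping number $w$, with any number of components. Then $b(Q(C))\ge w\cdot b(C)$.*

*Proof.* This is Schultens' argument. Let $V$ be the companion solid torus. Choose a position in which $Q(C)$ has $b(Q(C))$ maxima and, subject to this, $\partial V$ has as few critical points as possible. By Lemmas 1–3 of [Sch], $\partial V$ has no inessential saddles and no nested saddles. Those lemmas are stated for knots, but their proofs never use connectedness. Each move is an isotopy of $\partial V$ that carries the 1-manifold along without adding critical points, and the only other input is that $V$ is knotted.

By Remark 2 of [Sch], $V$ then consists of vertical cylinders and of one ball for each maximum or minimum of $\partial V$. A core of $V$ has as many maxima as $\partial V$, so there are at least $b(C)$ balls at maxima. Each lies above two level meridian disks, which together meet the link at least $2w$ times. So each contains at least $w$ maxima of the link. $\square$

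**Lemma 2** (The Covering Lemma). *The preimage $\tilde Q$ of a pattern $Q$ in a finite cyclic cover of $S^1\times D^2$ has the same wrapping number $w$.*

*Proof.* Let $D_i$ be the lifts of a meridian disk that meets $Q$ in $w$ points. Call the number of points of $\tilde Q$ on a disk its weight. A meridian disk that misses all the $D_i$ projects injectively, so it has weight at least $w$.

Suppose some meridian disk $E$ has weight less than $w$. Choose $E$ so that $\partial E$ misses the $D_i$ and the number of circles of intersection is least. Among all subdisks of $E$ and of the $D_i$ bounded by these circles, consider those of least weight.

One of them lies in some $D_i$. For otherwise there is an innermost subdisk $E'\subset E$ whose boundary bounds a disk $D'\subset D_i$ of greater weight. Then $(D_i-D')\cup E'$ can be pushed off all the lifts, and it has weight less than $w$.

So there is an innermost subdisk $D'\subset D_i$ of least weight. Replace the subdisk of $E$ bounded by $\partial D'$ with a parallel copy of $D'$. This removes a circle without raising the weight, a contradiction. $\square$

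**Lemma 3** (The Transplant Lemma). *Let $Q_1,Q_2$ be Legendrian knots in $J^1(S^1)$ with winding number $n$ and wrapping number $w \ge 1$. Suppose $Q_1$ is smoothly isotopic to $(Q_2^*)_k$, where $k\ge1$. Then*
$$sl(Q_1)+sl(Q_2)\le k(n^2-w).$$

*Proof.* Let $N$ be large and even, set $r=Nk/2-1$, and let $C$ be the $(r,r+1)$ torus knot. It has bridge number $r$ [S] and a grid diagram of size $2r+1<Nk$. By (1), after stabilizing, there are Legendrian representatives $C_1$ of $C$ and $C_2$ of $C^*$ with $tb(C_1)+tb(C_2)=-Nk$. Again by (1),
$$|rot(C_1)|+|rot(C_2)|\le Nk-2\beta(C)\le2.$$

Let $\tilde Q_i$ be the link whose front is that of $Q_i$ repeated $N$ times. Then $\tilde Q_1$ is smoothly $(\tilde Q_2^*)_{Nk}$, so the links $\Lambda_i=S(C_i,\tilde Q_i)$ are smoothly mirror images. By (1) and Lemmas 1 and 2,
$$N\big(sl(Q_1)+sl(Q_2)\big)-n^2Nk-2n\ \le\ sl(\Lambda_1)+sl(\Lambda_2)\ \le\ -2b(\Lambda_1)\ \le\ -w(Nk-2).$$
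Divide by $N$ and let $N\to\infty$. $\square$

**Definition 3.** By [EF], every Legendrian unknot $\mu$ is obtained from the unknot with $tb=-1$ by some number $a$ of positive and $a'$ of negative stabilizations. Set $p(\mu)=\min(a,a')$. Write $W(\mu)$ or $W(a,a')$ for the exterior of a standard neighborhood of $\mu$. A knot $J$ *carries* $W(a,a')$ if there is a contact embedding of $W(a,a')$ onto a tubular neighborhood of $J$ that preserves Seifert longitudes.

The solid torus $W(0,0)$ is a standard neighborhood of an unknot $U_0$ with $tb=-1$. The $i$-th stabilization of $\mu$ adds to it a basic slice with slopes $-1/i$ and $-1/(i+1)$, whose sign records the sign of the stabilization. Reversing $\mu$ exchanges $a$ and $a'$.

**Lemma 4** (The Unknotting Lemma). *Let $\Lambda$ be a Legendrian knot of type $P(J)$. There are a Legendrian knot $L$ of type $J$, with $t=tb(L)$, a Legendrian unknot $\mu$, and a Legendrian knot $\Lambda^\circ\subset W(\mu)$ representing the pattern $P_{-t-1}$, such that*
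$$tb(\Lambda)=tb(\Lambda^\circ)+n^2(t+1),\qquad rot(\Lambda)=rot(\Lambda^\circ)+n\,rot(L).\tag{2}$$
*If $p=p(\mu)\ge1$, then $J$ is slice, $t=-1$, and $J$ carries $W(p-1,p)$.*

*Proof.* Take a companion solid torus $V\supset\Lambda$ with convex boundary. By tightness its dividing slope $s$ is finite. By [H, §5.3], $V$ is the union of a solid torus $V_0$ with two dividing curves of slope $s$ and a nonrotative layer, and such a layer embeds in an invariant collar of $\partial V_0$. So there is a contact embedding $V\to V_0$ that is smoothly isotopic to the identity.

Set $t=\lfloor s\rfloor$. Then $V_0$ consists of a standard neighborhood of a Legendrian core $L$ with $tb(L)=t$, together with basic slices along the shortest increasing Farey path from $t$ to $s$.

*Claim* (compare [ELT]). If two consecutive slices have opposite signs, then $J$ is slice, $t=-1$, and the torus $T$ between them has slope $-1/i$ for some $i$.

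Such a torus is called mixed. By the theorem of Christian and Menke [CM, Theorem 1.1], an exact filling of a contact manifold containing a mixed torus $T$ arises by attaching a round 1-handle $S^1\times D^1\times D^2$ to another filling. Here $T=S^1\times 0\times\partial D^2$, and $\partial D^2$ meets each dividing curve once.

Apply this to $B^4$. Two parallel curves on $T$ in the class of $\partial D^2$ bound disjoint disks in $B^4$, so their linking number is zero. Their slope is therefore $0$ or $\infty$. It is a Farey neighbor of the dividing slope of $T$, which lies in $(t,t+1)$, so it is $0$. Hence $J$ is slice and the dividing slope is $\pm1/i$. Since $t\le-1$ by Remark 1, the Claim follows.

Now change the framing by subtracting $t+1$ from all slopes. The path becomes $-1,-1/2,\dots,-1/a$, followed by a possibly empty tail lying in $[-1/a,-1/(a+1))$. By the Claim, all slices of the tail have the same sign. So they form an initial part of the basic slice of that sign from $-1/a$ to $-1/(a+1)$.

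Let $\mu$ have one stabilization of the corresponding sign for each of the first $a-1$ slices, and one more for the tail if there is a tail. Then $V_0$, and hence $V$, embeds in $W(\mu)$ with $L$ going to $U_0$. Let $\Lambda^\circ$ be the image of $\Lambda$. The first equation in (2) records the change of framing. The second holds because the two trivializations of the contact planes over $V$ differ by a class in $H^1(V)$ whose value on $L$ is $rot(L)$.

If $p\ge1$, then both signs occur. So $J$ is slice, $t=-1$, and the framing was not changed. Omitting the tail omits at most one stabilization, so $V_0$ contains $W(p-1,p)$. $\square$

**Lemma 5** (The Gathering Lemma). *Let $\Lambda\subset W(\mu)$ be a Legendrian knot with winding number $n$ and wrapping number $w\ge2$. Set $\rho=p(\mu)+1$. There are Legendrian knots $\Lambda',\Lambda''\subset W(0,0)$ representing the same pattern as $\Lambda$, such that*
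$$tb(\Lambda)\le tb(\Lambda')+w\rho-1,\qquad sl(\Lambda)\le sl(\Lambda'')+w\rho+n-2.$$

*Proof.* Let $D$ be a convex disk bounded by $\mu$ that meets $\Lambda$ transversely in $w$ points. After a small Legendrian isotopy, these points lie on distinct leaves of the characteristic foliation that cross the dividing set $\Gamma$. Slide $\Gamma$ along the leaves until it contains the points.

Whether a contact vector field is transverse to $D$, and which dividing set it induces, depend only on the restriction of its Hamiltonian to $D$. So we may choose the Hamiltonian to vanish on $\Lambda$, which makes the field tangent to $\Lambda$. After cutting it off, we obtain an invariant neighborhood $D\times\mathbf R$, with vertical coordinate $z$, that meets $\Lambda$ in $w$ vertical lines over points of $\Gamma$.

*Claim.* Suppose two arcs of $\Gamma$ border a region $R$ of $D-\Gamma$. A point of $\Lambda\cap D$ can be moved from one arc to the other by a smooth isotopy of $\Lambda$ in the complement of $\mu$. This lowers $tb$ by $1$ and changes $rot$ by $\pm1$. The sign is reversed if either the sign of $R$ or the direction of the strand is reversed.

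Call the point $x$, and let $y$ be an unoccupied point of the other arc. By Legendrian realization, we may assume that a Legendrian arc $\gamma$ crosses $R$ from $x$ to $y$. This moves $D$ through graphs in $D\times\mathbf R$ and fixes $\Gamma$. Replace $x\times[-1,1]$ by the other three sides of the rectangle $\gamma\times[-1,1]$, and round the corners. The new knot is again vertical near $D$.

The contact planes are tangent to the rectangle exactly along its vertical sides. They make a left-handed half turn along each horizontal side, so $tb$ drops by $1$. To find $rot$, trivialize the planes over the rectangle by $\dot\gamma$. The pair $(\dot\gamma,\partial_z)$ gives opposite orientations to the planes at $x$ and at $y$, and its orientation at $x$ is determined by the sign of $R$. The tangent of an upward strand passes through $\partial_z,\dot\gamma,\partial_z,-\dot\gamma,\partial_z$. These are four quarter turns in the same direction, and that direction is determined by the sign of $R$. For a downward strand the direction is reversed. This proves the Claim.

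Let $\mu$ have $a$ positive and $a'$ negative stabilizations. The formulas for $tb(\mu)$ and $rot(\mu)$ in terms of $\Gamma$ show that $D-\Gamma$ has $a+1$ regions of one sign and $a'+1$ of the other. So the tree dual to $\Gamma$ is bipartite and has only $\rho$ vertices of one color. Its diameter is at most $2\rho$. Choose a root within distance $\rho$ of every vertex, and an edge $e$ at the root.

Use the Claim to move all $w$ points to the arc $e$. Each point passes through at most one vertex at each of the depths $\rho-1,\dots,1,0$. By our choice of $e$, we can arrange that any one specified point skips depth $0$. Thus $tb$ drops by at most $w\rho-1$.

Next fix $\epsilon=\pm1$ with $sl(\Lambda)=tb(\Lambda)+\epsilon\,rot(\Lambda)$. Each step lowers $tb+\epsilon\,rot$ by $0$ or $2$. Strands of one direction pay $2$ only at even depths, hence at most $2\lceil\rho/2\rceil$ each. The others pay only at odd depths, hence at most $2\lfloor\rho/2\rfloor$ each. The numbers of strands of the two kinds differ by $n$, so the total is at most $w\rho+n$. If there is a strand of the first kind, we save $2$ by letting it skip depth $0$. If there is none, then $n=w\ge2$ and the total is at most $w\rho$. In both cases it is at most $w\rho+n-2$.

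Once the points lie on one arc of $\Gamma$, enclose them by a circle $\mu'\subset D$ that meets $\Gamma$ twice, and Legendrian realize it. Then $tb(\mu')=-1$, and $\mu'$ is isotopic to $\mu$ in the complement of the new knot. So the new knot lies in $W(\mu')=W(0,0)$ and represents the same pattern. $\square$

**Lemma 6** (The Capacity Lemma). *If a nontrivial slice knot $J$ carries $W(p-1,p)$, then $\alpha(J)\ge2p+2$.*

*Proof.* Since $\alpha(J)\ge 2b(J)\ge4$, we may assume $p\ge2$. Set $j=2p-2$. The image of $U_0$ shows that $TB(J)=-1$.

Let $Z$ be the pattern formed by joining two parallel cores by a short band with $j$ negative crossings. It is the closure of the rational tangle $-1/j$, in the convention where a right-handed half twist of the two cores is the tangle $1$.

*Claim.* $TB(Z(J))\ge-1$.

Draw a front $Q$ in $J^1(S^1)$ from left to right as follows. Begin with two strands and open a left cusp between them. Cross the upper two strands once and the lower two $j-1$ times. Close the middle two with a right cusp, and cross the remaining two once.

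This is the tangle $(j-1)/j+1=2-1/j$, so $Q_{-1}=Z$. Since $j$ is even, the winding number is zero, all $j+1$ crossings are negative, and both cusps are traversed in the same vertical direction. Thus $S(U_0,Q)\subset W(0,0)$ represents $Z$ with $tb=-2p$ and $|rot|=1$, while its axis has $tb=-1$.

The link formed by $Z(U)$ and its axis is a pretzel link with entries $2,-2$ and otherwise $\pm1$. It is therefore a two-bridge link, and an isotopy exchanges its components. After the exchange we see $Z$ represented with $tb=-1$ in $W(p-1,p)$. The Claim follows.

Grade Khovanov homology by $\kappa=q-h$, the quantum degree minus the homological degree. Ng's bound [Ng] says that the homology of a link vanishes for $\kappa<TB$. By universal coefficients this holds over any field. It is convenient to grade the complex of a diagram by $\kappa$ minus the writhe. This grading needs no shifts when a crossing is resolved, and the differential lowers it by $1$. We work over $\mathbf F_2$, write $h_e$ for the dimension of homology in degree $e$, and write $\{i\}$ for an upward shift by $i$.

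Start from a diagram of $J$ with writhe zero. Let $\mathcal A$ be the complex of its two-strand parallel, and let $\mathcal O$ be the complex of the unknot obtained by inserting an untwisted band. Let $\mathcal Z$ be the complex of $Z(J)$. The three diagrams have writhes $0$, $0$ and $-j$. The parallel has a Legendrian representative with $tb=-2$, namely the satellite of a $tb=-1$ representative of $J$ by a positive full twist. So by Ng's bound,
$$h_e(\mathcal A)=0\quad (e\le-3),\qquad h_e(\mathcal Z)=0\quad (e\le j-2).$$

The standard simplification of a twist region [Kh, §6.2; BN] makes $\mathcal Z$ homotopy equivalent to the total complex of
$$\mathcal O\longrightarrow\mathcal A\xrightarrow{\ X\ }\mathcal A\{1\}\xrightarrow{\ X\ }\cdots\xrightarrow{\ X\ }\mathcal A\{j-1\},$$
where $X$ is the sum of the basepoint maps on the two strands. Let $\mathcal E_i$ be the complex formed by the first $i$ copies of $\mathcal A$. Up to this equivalence we have exact sequences
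$$0\to\mathcal E_j\to\mathcal Z\to\mathcal O\to0,$$
$$0\to\mathcal A\{j-1\}\to\mathcal E_j\to\mathcal E_{j-1}\to0,$$
$$0\to\mathcal E_{j-1}\{1\}\to\mathcal E_j\to\mathcal A\to0.$$
The first gives $h_e(\mathcal E_j)\le h_{e+1}(\mathcal O)$ for $e\le j-2$. The second gives $h_e(\mathcal E_{j-1})\le h_e(\mathcal E_j)$ for $e\le j-3$. The third then gives
$$h_e(\mathcal A)\le h_e(\mathcal E_j)+h_{e-2}(\mathcal E_{j-1})\le h_{e+1}(\mathcal O)+h_{e-1}(\mathcal O)\qquad(e\le j-2).\tag{3}$$
The right side is the coefficient of $y^e$ in $(y^{-1}+y)^2$.

We now find a degree in which $\mathcal A$ has more homology than this. Since $J$ is slice, Lee's spectral sequence runs from $Kh(J;\mathbf Q)$ to two classes with $h=0$ and $q=\pm1$, and its differentials raise $\kappa$ by at least $3$ [Ra]. Some differential is nonzero. Otherwise the exact sequence relating reduced and unreduced homology would force the reduced homology to have rank one, and $J$ would be trivial by [KM].

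By (1), duality, and Ng's bound for $J^*$, the homology of $J$ lies in degrees $\kappa\le\alpha(J)-1$. So the source of a nonzero differential has degree $i\le\alpha(J)-4$. Hence the Poincaré polynomial of $Kh(J)$ with respect to $\kappa$ is at least $y^{-1}+y+y^i$, coefficient by coefficient. This holds over $\mathbf Q$ and therefore over $\mathbf F_2$.

For a two-component link of linking number zero, the Batson–Seed spectral sequence [BS] shows that in each degree $\kappa$ the homology of the link is at least as large as the tensor product of the homologies of its components. So $h_{i-1}(\mathcal A)$ exceeds the coefficient of $y^{i-1}$ in $(y^{-1}+y)^2$. By (3), $i-1\ge j-1$. Thus $\alpha(J)-4\ge i\ge2p-2$. $\square$

**Remark 2.** Suppose a vertical line meets the front of a link $Q\subset J^1(S^1)$ in $q$ points, all on one component. Stabilize $L$, and insert a positive full twist in $Q$ at this line. The smooth type of $S(L,Q)$ in the companion solid torus is unchanged. If that component has winding number $n$, the twist adds $n^2-q$ to its $tb$ and the stabilization subtracts $n^2$. So its $tb$ drops by $q$, and that of each other component is unchanged.

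The next lemma is needed only for the examples. It is a quantitative form of Yasui's construction [Y].

**Lemma 7** (The Absorption Lemma). *There are slice knots $J_m$, $m\ge0$, and a constant $c$ such that*
$$2m-c\le2\beta(J_m)\le\alpha(J_m)\le2m+c,$$
*and such that $J_m$, with either orientation, carries $W(a,a')$ whenever $m\ge c(a+a'+1)$.*

*Proof.* Write the square knot $J_0$ as a band sum of a two-component unlink. Let $J_m$ be obtained by adding $m$ full twists to the band, in a direction fixed below. The skein relation for the HOMFLY polynomial $H(v,z)$ gives $H(J_m)-1=v^{\pm2m}(H(J_0)-1)$, and $H(J_0)\ne1$. The lower bound now follows from the Morton–Franks–Williams inequality $2\beta-2\ge\operatorname{span}_vH$ [Mo, FW]. The upper bound follows from $\alpha\le cr+2$, where $cr$ is the crossing number [BP].

Let $\gamma$ be a small circle around the band. Let $Y=S^1\times S^2$ be the result of $0$-surgery on $\gamma$, with dual knot $\gamma'$. Sliding over $\gamma$ changes any crossing with the band, so $J_0$ is an unknot in $Y$. Its Seifert longitude is unchanged, since $lk(J_0,\gamma)=0$. The integral surgeries on $\gamma'$ return $S^3$ and twist the band. Fix the direction of twisting so that lowering the surgery coefficient by one raises $m$ by one.

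Present the Stein fillable structure on $Y$ as contact $(+1)$-surgery on a small unknot $u$ with $tb=-1$, placed in the standard neighborhood $S^3-W(0,0)$. Identify a neighborhood of $J_0$ with $W(0,0)$, using either orientation of the core. Make $\gamma'$ Legendrian in $S^3-W(0,0)-u$. Some vertical line misses the front of $u$ and meets that of $\gamma'$ in, say, $q$ points.

By Remark 2, we may replace $W(0,0)$ by $W(a,a')$ at the price of lowering the contact framing of $\gamma'$ by $q(a+a')$. We may lower it further by stabilizing $\gamma'$. Legendrian surgery on $\gamma'$ now gives a Stein fillable, hence standard, $S^3$. In it, $W(a,a')$ is a neighborhood of $J_m$. Every $m\ge m_0+q(a+a')$ occurs, where $m_0$ is a constant. $\square$

**Theorem 1.** *Let $K$ be a satellite knot with companion $J$, winding number $n$ and wrapping number $w$. Set $\lambda=w/2$ if $J$ is slice and one of $TB(J)$, $TB(J^*)$ equals $-1$. Otherwise set $\lambda=w$. Then*
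$$\alpha(K)-2\ge n(\alpha(J)-2),\qquad \beta(K)-1\ge n(\beta(J)-1),\tag{4}$$
$$\alpha(K)-2\ge\lambda(\alpha(J)-2),\qquad \beta(K)-1>\lambda(\beta(J)-1)-n.\tag{5}$$
*In particular, $\alpha(K)\ge\alpha(J)$ and $\beta(K)\ge\beta(J)$.*

*Proof.* Let $\Lambda_1$ and $\Lambda_2$ be any Legendrian representatives of $K=P(J)$ and $K^*=P^*(J^*)$. Apply Lemma 4 to each, obtaining $L_i$, $t_i$, $\mu_i$ and $\Lambda_i^\circ$. Set $k=-t_1-t_2$ and $R=|rot(L_1)|+|rot(L_2)|$. By (1),
$$k\ge\alpha(J),\qquad k-R\ge2\beta(J).\tag{6}$$

The knot $\Lambda_1^\circ$ has type $A=P_{-t_1-1}(U)$, and $\Lambda_2^\circ$ has type $B^*$, where $B=P_{t_2+1}(U)$. Now $A$ is obtained from $B$ by $k-2$ right-handed full twists of linking number $n$. So the connected sum of $A$ with the concordance inverse of $B$ bounds a disk in a punctured $\#^{k-2}\overline{\mathbf{CP}}{}^2$, in the class $(n,\dots,n)$.

By [OS, Theorem 1.1], a knot bounding such a disk in the class $(n_1,\dots,n_g)$ has $2\tau\le\sum(n_i^2-|n_i|)$. With Remark 1 this gives
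$$sl(\Lambda_1^\circ)+sl(\Lambda_2^\circ)\le2\tau(A)-2\tau(B)-2\le(k-2)(n^2-n)-2.$$
Hence, by (2),
$$tb(\Lambda_1)+tb(\Lambda_2)\le-n(k-2)-2,\qquad sl(\Lambda_1)+sl(\Lambda_2)\le-n(k-R-2)-2.$$
Together with (1) and (6), this proves (4).

If $n\ge\lambda$, then (5) follows from (4). So assume $n<\lambda$, which forces $w\ge2$. Set $\rho_i=p(\mu_i)+1$.

*Claim.* $w(k-\rho_1-\rho_2)\ge\lambda(k-2)$.

This is clear if $\rho_1=\rho_2=1$. Suppose instead that, say, $\rho_1>1$. By Lemma 4, $J$ is slice and $t_1=-1$, so $\lambda=w/2$. Since $k>2$, we have $t_2\ne-1$, so $\rho_2=1$. By Lemmas 4 and 6, $\rho_1\le\alpha(J)/2\le k/2$. The Claim follows.

Apply Lemma 5 to $\Lambda_i^\circ$. The resulting knots in $W(0,0)$ have the form $S(U_0,Q_i')$ and $S(U_0,Q_i'')$. Here $Q_1',Q_1''$ have type $P_{-t_1}$, and $Q_2',Q_2''$ have type $(P_{t_2})^*$. By (2),
$$tb(\Lambda_i)\le tb(Q_i')+n^2t_i+w\rho_i-1,$$
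$$sl(\Lambda_i)\le sl(Q_i'')+n^2t_i+n|rot(L_i)|+w\rho_i+n-2.$$
Lemma 3 applies to the pair $Q_1',Q_2'$ and to the pair $Q_1'',Q_2''$. Summing over $i$ and using the Claim, we obtain
$$tb(\Lambda_1)+tb(\Lambda_2)\le-\lambda(k-2)-2,$$
$$sl(\Lambda_1)+sl(\Lambda_2)\le-\lambda(k-2)+nR+2n-4\le-\lambda(k-R-2)+2n-4.$$
By (1) and (6), this proves (5).

The last assertion follows from (4) if $n\ge1$. If $n=0$, then $w\ge2$, so $\lambda\ge1$ and it follows from (5). $\square$

**Remark 3.** A grid diagram of size $\alpha$ has at most $(\alpha-2)^2$ crossings, and $cr(K)\ge\alpha(K)-2$ by [BP]. So Theorem 1 gives $cr(K)\ge\frac12\,(w^2cr(J))^{1/2}$ for every satellite knot. The corresponding bound in [Ke] is $\frac25\,(w^2cr(J))^{1/11}$.

**Theorem 2.** (a) *For every $n\ge1$ and all large $m$, the $(n,-1)$-cable $K$ of $J_m$ satisfies*
$$\alpha(K)-2=n(\alpha(J_m)-2),\qquad\beta(K)-1=n(\beta(J_m)-1).$$

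(b) *There is an $\epsilon>0$ such that infinitely many $J_m$ have a satellite $K$ of wrapping number $2$ with*
$$\alpha(K)\le(2-\epsilon)\,\alpha(J_m),\qquad\beta(K)\le(2-\epsilon)\,\beta(J_m).$$

*Proof.* For large $m$, the knot $J_m$ is nontrivial, is slice, and carries $W(0,0)$. So $TB(J_m)=SL(J_m)=-1$. By (1),
$$TB(J_m^*)=1-\alpha(J_m),\qquad SL(J_m^*)=1-2\beta(J_m).$$

(a) The $(n,-1)$-cable of $U$ is an unknot. Realize it with $tb=-1$, and take a Legendrian approximation $\mu$ of its axis. For large $m$, the knot $J_m$ carries $W(\mu)$. Hence $SL(K)\ge TB(K)\ge-1$.

The mirror image $K^*$ is the $(n,1)$-cable of $J_m^*$. Let $L$ represent $J_m^*$, with $t=tb(L)<0$. The satellite of $L$ by the positive braid $(\sigma_1\cdots\sigma_{n-1})^{1-nt}$ represents $K^*$. It has $tb=n(t+1)-1$ and $sl=n(sl(L)+1)-1$. Thus
$$TB(K^*)\ge-n(\alpha(J_m)-2)-1,\qquad SL(K^*)\ge-2n(\beta(J_m)-1)-1.$$
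By (1), these give the inequalities opposite to (4).

(b) Let $K_0\cup\mu\cup\nu$ be the Borromean rings. Replace neighborhoods of $\mu$ and $\nu$ by the exteriors of nontrivial knots $J$ and $J'$, exchanging meridians and longitudes. This turns $K_0$ into a generalized Whitehead double $B(J,J')\subset S^3$, of the kind studied in [Le].

The three exteriors are glued along incompressible tori, so $B(J,J')$ is a satellite with companion $J$. The curve $\mu$ bounds a disk that misses $\nu$ and meets $K_0$ twice, so the wrapping number is $2$. By the symmetries of the Borromean rings, $B(J,J')^*=B(J'^*,J^*)$, up to reversing the orientations of the companions.

*Claim.* There is a constant $c'$ with the following property. If $TB(J')=-k$, if $0\le j<k$, and if $m\ge c'(j+1)$, then
$$TB(B(J_m,J'))\ge-2(k-j)-c'.$$

In the exterior of $\nu$, the link $K_0\cup\mu$ is the Bing double of the core. Realize it as $S(U_0,Q)$, where one vertical line meets the front of $Q$ only in two points of $K_0$, and another meets it only in two points of $\mu$. Apply Remark 2 a total of $k-1$ times, $j$ times at the second line and otherwise at the first. The link now lies in a standard neighborhood $N$ of an unknot with $tb=-k$. Up to additive constants, $tb(\mu)=-2j$ and $tb(K_0)=-2(k-j)$.

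By Lemma 7 we may re-embed $W(\mu)$ as a neighborhood of $J_m$. The solid torus $S^3-N$ is a neighborhood of $\nu$. Since $\mu\cup\nu$ is an unlink, it remains unknotted and keeps its longitude. Its new exterior is thus a tight solid torus with two dividing curves of slope $-k$. It is therefore contactomorphic to a standard neighborhood of a Legendrian representative of $J'$, and we re-embed it as one. Neither re-embedding changes $tb(K_0)$, and the result has type $B(J_m,J')$. This proves the Claim.

Take $K=B(J_m,J_l^*)$, where $l$ is large and $m=Ml$ for a fixed large integer $M$. Since $-TB(J_l^*)\le2l+c$, we may apply the Claim with $j=k-1$. This bounds $TB(K)$ below by a constant. Applying the Claim to $K^*$ with $j=\lfloor l/c'\rfloor-1$ gives
$$TB(K^*)\ge-2\alpha(J_m)+2l/c'-O(1).$$
By (1) and Lemma 7,
$$2\beta(K)\le\alpha(K)\le4m-\frac{2m}{c'M}+O(1).$$
Both $2\beta(J_m)$ and $\alpha(J_m)$ are $2m+O(1)$, so (b) follows. $\square$

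**Remark 4.** Theorems 1 and 2 show that the best constant $\theta$ for which $\alpha(K)-2\ge\theta\, w\,(\alpha(J)-2)$ holds for all satellite knots satisfies $\frac12\le\theta<1$. We have not determined $\theta$, nor whether the term $-n$ in (5) is needed.
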